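\documentclass[10pt]{article}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bW}{\mathbb{W}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\re}{\mathrm{e}}
\newcommand{\ri}{\mathrm{i}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\dett}{\det\nolimits_3}
\newcommand{\lan}{\langle}
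\newcommand{\ran}{\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Two-dimensional Yukawa Quantum Field Theory\\ at arbitrary coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct the scalar and the pseudoscalar Yukawa model in the plane for all values of the coupling constant and of the masses, and prove that it satisfies the Osterwalder-Schrader axioms other than clustering. Until now Euclidean invariance was available only in regimes with a convergent expansion. The theory is a limit of models on large spheres, whose rotations turn into the motions of the plane. The bounds that are uniform in the radius come from a chessboard estimate on the sphere, which we prove by folding the sphere along random great circles.
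\end{abstract}

\tableofcontents

\section{Introduction}

The two-dimensional Yukawa model $Y_2$ couples a Dirac field $\psi$ to a real scalar field $\phi$ through the term $\lambda\phi\bar\psi\psi$. Together with $P(\Phi)_2$ and $\Phi^4_3$ it is one of the three classical models of constructive field theory. The other two are known to define Wightman theories at every coupling. For $Y_2$ this has been proved only where a cluster expansion converges. The missing property is the rotational invariance of the infinite volume Schwinger functions, that is, the Lorentz invariance of the vacuum. For scalar models it follows from correlation inequalities, which are not available in the presence of fermions. In this paper we remove the restriction on the coupling. We use the idea, introduced by Duch, Dybalski and Jahandideh~\cite{DDJ} for $P(\Phi)_2$, of approximating the plane by spheres, which have as many symmetries as the plane. Our main new tool is an estimate that turns global bounds on the sphere into local ones, using reflection positivity in all great circles at once.

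Fix real parameters $\lambda\neq0$ and $m,b,a,h$. Let $\bS=\bS_R\subset\bR^3$ be the sphere of radius $R\geq1$ centered at the origin, with tangential gradient $\nabla$, Laplacian $\Delta$ and area $|\bS|$. Spinors are elements of $L^2(\bS;\bC^2)$. With the Pauli matrices $\tau=(\tau_1,\tau_2,\tau_3)$ we put
\[
 \gamma(x):=\tau\cdot x/R,\qquad D_0:=\tau\cdot\nabla-\gamma/R,\qquad D:=D_0+\ri b\gamma .
\]
Here $D_0$ is the skew-adjoint Dirac operator of the sphere and $\gamma$ is the chirality. The action of the model is
\[
 \int_{\bS}\Big(\tfrac12|\nabla\phi|^2+\tfrac a2\phi^2-h\phi+\bar\psi(D+m+\lambda\phi)\psi+\delta\,(m+\lambda\phi)^2\Big),
\]
where $\delta$ is the usual logarithmically divergent counterterm.

To give it a meaning we integrate out the fermions. Consider the Grassmann algebra generated by symbols $\psi(f)$, antilinear in the spinor $f$, and $\bar\psi(g)$, linear in the spinor $g$. For a bounded operator $G$ let $\omega_G$ be the linear functional which equals $\det[\lan f_i,Gg_l\ran]$ on the monomial
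\begin{equation}\label{eq:monomial}
 A=\psi(f_1)\bar\psi(g_1)\cdots\psi(f_k)\bar\psi(g_k)
\end{equation}
and vanishes on monomials with unequal numbers of $\psi$ and $\bar\psi$. Let $P_\Lambda:=1(|D|\leq\Lambda)$. For a real Lipschitz function $\sigma$ let $D_\Lambda(\sigma):=P_\Lambda(D+\sigma)P_\Lambda$, acting on the range of $P_\Lambda$, and
\begin{equation}\label{eq:F}
 F(\sigma;A):=\lim_{\Lambda\to\infty}\frac{\det D_\Lambda(\sigma)}{\det D_\Lambda(1)}\,\omega_{D_\Lambda(\sigma)^{-1}}(A)\,\re^{-\delta_\Lambda\int(\sigma^2-1)},
 \qquad
 \delta_\Lambda:=\frac{\Tr P_\Lambda(1-D^2)^{-1}}{2|\bS|}.
\end{equation}
The product of the first two factors is a polynomial in $\sigma$, so invertibility of $D_\Lambda(\sigma)$ is not needed. Let $V_N$ be the space of real spherical harmonics of degree at most $N$. For a bounded complex function $j$ we define
\begin{equation}\label{eq:model}
 \lan\re^{\phi(j)}A\ran_R:=\lim_{N\to\infty}\frac1{Z_{R,N}}\int_{V_N}\re^{\phi(j)}\,F(m+\lambda\phi;A)\,\re^{-\int(\frac12|\nabla\phi|^2+\frac a2\phi^2-h\phi)}\,\rd\phi,
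\end{equation}
where $Z_{R,N}$ is fixed by $\lan1\ran_R=1$. This is the Matthews-Salam formula, renormalized as in~\cite{Seiler}. The limits are shown to exist in Sec.~\ref{sec:uv} and~\ref{sec:stability}. Polynomials in $\phi$ are obtained by differentiating in $j$.

A scalar or $\bC^2$-valued function $f\in C^\infty_{\mathrm c}(\bR^2)$ is transported to a large sphere by $f_R(x):=f(x_1,x_2)1(x_3>0)$. The Schwinger functions are
\[
 \cS_R\big(\chi_1(f_1)\cdots\chi_n(f_n)\big):=\lan\chi_1(f_{1,R})\cdots\chi_n(f_{n,R})\ran_R,\qquad \chi_i\in\{\phi,\psi,\bar\psi\}.
\]
They are symmetric in the bosons and antisymmetric in the fermions. Let $\theta(x_1,x_2):=(-x_1,x_2)$, and let $\Theta$ be the antilinear, order-reversing map of the algebra of polynomials in the fields given by
\[
 \Theta\phi(f)=\phi(\bar f\circ\theta),\qquad\Theta\psi(f)=-\bar\psi(\tau_1f\circ\theta),\qquad\Theta\bar\psi(f)=-\psi(\tau_1f\circ\theta).
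\]
We write $|f|_*:=\sup_x(1+|x|)^3|f(x)|$. We can now state our result.

\begin{thm}\label{thm:main}
Let $\lambda\neq0$ and $m,b,a,h\in\bR$ be arbitrary. Every sequence of radii tending to infinity has a subsequence along which all Schwinger functions converge. Every limit $\cS$ has the following properties.
\begin{enumerate}
\item[(A)] There is $C$ such that $|\cS(\chi_1(f_1)\cdots\chi_n(f_n))|\leq C^nn!\prod_i|f_i|_*$ for all $n$.
\item[(B)] $\cS$ is invariant under all translations and rotations. The rotation $O_\alpha$ by the angle $\alpha$ acts on spinors by $f\mapsto\re^{-\ri\alpha\tau_3/2}f\circ O_\alpha^{-1}$.
\item[(C)] $\cS(\Theta A\cdot A)\geq0$ for every polynomial $A$ whose test functions are supported in $\{x_1>0\}$.
\item[(D)] The Schwinger functions of $\phi$ are the moments of a probability measure $\mu$ on $\mathscr S'(\bR^2)$. For every $\varepsilon>0$ there is $C_\varepsilon$ such that for all real $f\in C^\infty_{\mathrm c}(\bR^2)$
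\begin{equation}\label{eq:subgaussian}
 \int\re^{\phi(f)}\mu(\rd\phi)\leq\exp\big((\varepsilon\|f\|_\infty^2+C_\varepsilon)\,|\supp f|\big).
\end{equation}
\item[(E)] Some truncated Schwinger function of $\phi$ of order at least three is non-zero at non-coinciding points. So is the two-point or the four-point function of the fermions.
\end{enumerate}
\end{thm}

\begin{rem}
The case $b=0$ is the scalar model with fermion mass $m$. A constant chiral rotation turns the case $m=0$ into the pseudoscalar model with fermion mass $|b|$. The bare masses may vanish, and $a$ may be negative.
\end{rem}

\begin{rem}
Items (A)--(C) and the graded symmetry are the Osterwalder-Schrader axioms without clustering, and (A) contains the growth condition of~\cite{OS}. The reconstruction theorem~\cite{OS} thus gives fields on Minkowski space that satisfy the Wightman axioms, except perhaps for the uniqueness of the vacuum. By (E) the field $\phi$ is not a generalized free field.
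\end{rem}

\begin{rem}
We prove neither clustering nor uniqueness of the limit, and we do not compare it with the weak coupling construction. Clustering is not expected for all parameters, since the pseudoscalar model has a phase transition~\cite{BalabanGawedzki}.
\end{rem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The convergence and Items (A), (C), (D) are Proposition~\ref{prop:limit}. They rest on the reflection positivity of $\lan\cdot\ran_R$ proved in Sec.~\ref{sec:reflection} and on the a priori bound of Sec.~\ref{sec:apriori}. Item (B) is Proposition~\ref{prop:invariance}. Item (E) follows from Propositions~\ref{prop:boson} and~\ref{prop:fermion} together with Lemma~\ref{lem:contact}.
\end{proof}

The $Y_2$ model was first constructed in the Hamiltonian setting by Glimm and Jaffe~\cite{GJ} and Schrader~\cite{Schrader}. Its local algebras are Lorentz covariant at every coupling~\cite{McBryanPark}, but this does not give an invariant vacuum. The Euclidean theory in a finite volume is due to Seiler~\cite{Seiler}. Stability bounds linear in the volume were proved for all couplings and masses by McBryan~\cite{McBryan} and by Seiler and Simon~\cite{SeilerSimon}. The Wightman axioms were verified at weak coupling by Magnen and S\'en\'eor~\cite{MS} and by Cooper and Rosen~\cite{CR}; see also~\cite{Lesniewski}. Ba{\l}aban and Gaw\k{e}dzki~\cite{BalabanGawedzki} treated the pseudoscalar model at large fermion mass by a low temperature expansion. We refer to~\cite{Summers} for a survey. The more recent work on the stochastic quantization of the model~\cite{ABDG,CHP} keeps an ultraviolet regularization of the fermions. To our knowledge Theorem~\ref{thm:main} is the first construction of a Euclidean invariant $Y_2$ theory outside the range of expansions.

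In~\cite{DDJ} the bounds uniform in $R$ come from an energy estimate for the stochastic quantization equation. This needs a local coercive drift, which the fermion determinant does not provide. We first prove only bounds of size $\re^{C|\bS|}$. The upper bound uses a transport inequality, as a static substitute for the variational method of~\cite{BarashkovGubinelli}. It also uses two facts from the classical theory~\cite{Seiler,McBryan,SeilerSimon}: the operator in the determinant is skew-adjoint to leading order, and the fermion loop dominates any finite boson mass term. On a torus one would pass from global to local bounds by the chessboard estimate~\cite{FILS}. A large sphere has no tiling by small cells generated by reflections, so we fold it along random great circles instead. Random folding maps were studied in connection with rearrangements~\cite{BurchardFortier,BCD}; we are not aware of an earlier use in field theory. The Fermi fields are then bounded by the ordinary chessboard estimate in thin wedges.

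The paper is organized as follows. Sec.~\ref{sec:uv} removes the ultraviolet cutoffs and Sec.~\ref{sec:stability} bounds the partition function from below. Sec.~\ref{sec:reflection} proves reflection positivity on the sphere, from which Sec.~\ref{sec:apriori} derives the a priori bound. The limit is taken in Sec.~\ref{sec:limit}. Its invariance is proved in Sec.~\ref{sec:Euclidean} and its non-triviality in Sec.~\ref{sec:nontrivial}. The appendices contain the estimates for the Dirac operator, for determinants and for the free field. Constants never depend on $R$ unless we say so. We write $\|\cdot\|_p$ for $L^p$ norms, $\|\cdot\|_{\cI_p}$ for Schatten norms, $s_n(K)$ for singular values, $\|u\|^2_{H^1}:=\|u\|_2^2+\|\nabla u\|_2^2$ and $\tr:=|\bS|^{-1}\Tr$.

\section{Ultraviolet limit}\label{sec:uv}

In this section we express~\eqref{eq:model} through a regularized determinant and prove an upper bound that is uniform in the cutoff and exponential in the area.

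\begin{rem}\label{rem:shift}
The substitution $\phi\to\phi+c$ in~\eqref{eq:model}, with a constant $c$, replaces $(m,h)$ by $(m+\lambda c,h-ac)$. We may therefore assume that $m\geq1$ exceeds any threshold that does not depend on $h$ or $R$.
\end{rem}

\begin{dfn}\label{dfn:K}
Let $S:=(D+m)^{-1}$ and $T:=(m^2-D^2)^{-1/2}$. The operator $U:=ST^{-1}$ is unitary. For real Lipschitz $v$ put
\[
 K_v:=UT^{1/2}vT^{1/2},\qquad Q(v):=-\tfrac14\|Sv+vS^*\|^2_{\cI_2},\qquad d:=\tfrac12\tr\big((1-D^2)^{-1}-T^2\big).
\]
For $K\in\cI_3$ with eigenvalues $z_n$ let $\dett(1+K):=\prod_n(1+z_n)\re^{-z_n+z_n^2/2}$ and
\[
 \Omega(K;A):=\dett(1+K)\,\omega_{G(K)}(A),\qquad G(K):=T^{1/2}(1+K)^{-1}UT^{1/2}.
\]
For the monomial~\eqref{eq:monomial} let $[A]:=\|f_1\wedge\dots\wedge f_k\|\,\|g_1\wedge\dots\wedge g_k\|$. The exterior products are taken in the Hilbert space with norm $\|f\|_{-1/2}:=\|(1-D_0^2)^{-1/4}f\|_2$.
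\end{dfn}

Note that $G(K_v)=(D+m+v)^{-1}$. By Lemma~\ref{lem:det} the function $\Omega(\cdot;A)$ extends continuously to all of $\cI_3$. By Lemma~\ref{lem:K} we have $K_v\in\cI_3$ and $Q(v)=-\lan v,qv\ran$, where $q$ is a function of $\Delta$ with $0\leq q\leq C(1-\Delta)^{1/4}$.

\begin{lem}\label{lem:F}
The limit~\eqref{eq:F} exists. There is $c>0$, depending on $R,m,b$, such that
\[
 F(m+v;A)=c\,\re^{Q(v)-d\int(2mv+v^2)}\,\Omega(K_v;A).
\]
Moreover $\Omega(K_v;1)\geq0$, $0\leq d\leq Cm^2$, and $\inf_Rd\to\infty$ as $m\to\infty$.
\end{lem}
\begin{proof}
We have $\det D_\Lambda(m+v)=\det D_\Lambda(m)\det(1+SP_\Lambda vP_\Lambda)$ and $\delta_\Lambda-\frac12\tr(P_\Lambda T^2)\to d$. Hence the formula follows from Lemma~\ref{lem:cutoff}, with
\[
 c=F(m;1)=\exp\big(\tfrac12\Tr(\log(1+t)-t)\big),\qquad t=(m^2-1)(1-D^2)^{-1}.
\]
On the range of $P_\Lambda$ we have $\gamma D_\Lambda(\sigma)=H+\ri b$, where $H=P_\Lambda\gamma(D_0+\sigma)P_\Lambda$ is self-adjoint. The conjugation $\cC$ of Lemma~\ref{lem:dirac} anticommutes with $H$ and with $\gamma$, so both have symmetric spectra. If $\pm e_1,\dots,\pm e_r$ are the eigenvalues of $H$, then $\det D_\Lambda(\sigma)=\prod_i(e_i^2+b^2)\geq0$. Finally, by Lemma~\ref{lem:dirac},
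\[
 d=\frac1{2\pi R^2}\sum_{n\geq1}\frac{n(m^2-1)}{(1+b^2+n^2/R^2)(m^2+b^2+n^2/R^2)}\leq Cm^2 .
\]
If $m\geq2(1+|b|)$, every $n$ with $(1+|b|)R\leq n\leq mR$ contributes at least $1/(16\pi n)$.
\end{proof}

\begin{dfn}\label{dfn:rho}
Let $X$ be the Gaussian field on $\bS$ with covariance $(1-\Delta)^{-1}$. For a finite-dimensional space $V$ of real Lipschitz functions let $X_V$ be the $H^1$-orthogonal projection of $X$ on $V$. Put
\[
 B:=\lambda^2q+\lambda^2d+\tfrac{a-1}2,\qquad\beta:=h-2m\lambda d,\qquad Y_V:=\lan X_V,BX_V\ran-\bE\lan X_V,BX_V\ran-\beta\textstyle\int X_V,
\]
and $\rho_V(j;A):=\re^{X_V(j)-Y_V}\,\Omega(K_{\lambda X_V};A)$. We define $\rho(j;A)$ by the same formula with $X$ and with the random variables $K_X$, $Y$ of Lemma~\ref{lem:stochastic}.
\end{dfn}

By Lemma~\ref{lem:F} the expression under the limit in~\eqref{eq:model} equals $\bE\rho_{V_N}(j;A)/\bE\rho_{V_N}(0;1)$.

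\begin{prop}\label{prop:upper}
For every $\varepsilon>0$ there is $m_\varepsilon$, independent of $h$, with the following property. If $m\geq m_\varepsilon$, there is $C$ such that for all $R$, $V$, $j$ and all monomials~\eqref{eq:monomial}
\begin{equation}\label{eq:upper}
 \big(\bE|\rho_V(j;A)|^2\big)^{1/2}\leq\re^{C_0k}\,[A]\,\exp\big(\varepsilon\|j\|_2^2+C|\bS|\big),
\end{equation}
where $C_0$ is an absolute constant. The same bound holds for $\rho(j;A)$. For every increasing sequence of spaces $V$ whose union is dense in $H^1$, $\rho_V(j;A)\to\rho(j;A)$ in $L^1(\bP)$.
\end{prop}
\begin{proof}
Let $x,u\in V$. Apply Lemma~\ref{lem:det} with $K'=K_{\lambda u}$ and $K''=K_{\lambda x}$, and use Lemma~\ref{lem:K}~(B), (C) and $T\leq(1-D_0^2)^{-1/2}$. We obtain, with an absolute constant $C_1$,
\[
 |\Omega(K_{\lambda(x+u)};A)|\leq\re^{C_0k}[A]\exp\Big(C_0\|K_{\lambda x}\|^3_{\cI_3}+C_1\lambda^2\big(\|u\|_2^2+m^{-2}\|\nabla u\|_2^2\big)\Big).
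\]
By Lemma~\ref{lem:F} we can choose $m_\varepsilon$ so that for $m\geq m_\varepsilon$ and all $R$
\[
 C_1\lambda^2m^{-2}\leq\tfrac18,\qquad B\geq\lambda^2d+\tfrac{a-1}2\geq C_1\lambda^2+\tfrac1{4\varepsilon}.
\]
Viewing $Y_V$ as a function on $V$, we have $-Y_V(x+u)=-Y_V(x)-\lan u,Bu\ran-2\lan Bx,u\ran+\beta\int u$. Moreover,
\[
 2|\lan Bx,u\ran|\leq16\|Bx\|^2_{H^{-1}}+\tfrac1{16}\|u\|_{H^1}^2,\qquad
 \beta\textstyle\int u\leq4\beta^2|\bS|+\tfrac1{16}\|u\|_2^2,\qquad
 |u(j)|\leq\varepsilon\|j\|_2^2+\tfrac1{4\varepsilon}\|u\|_2^2 .
\]
We may assume $[A]\neq0$. Let $\Phi:=2\log\big(|\rho_V(j;A)|/\re^{C_0k}[A]\big)$, as a function of $X_V$. The above bounds give $\Phi(x+u)\leq\Psi(x)+\frac12\|u\|^2_{H^1}$, where
\[
 \tfrac12\Psi(x):=C_0\|K_{\lambda x}\|^3_{\cI_3}-Y_V(x)+\Rea x(j)+16\|Bx\|^2_{H^{-1}}+4\beta^2|\bS|+\varepsilon\|j\|_2^2 .
\]
By Lemma~\ref{lem:stochastic} and the conditional Jensen inequality, $\frac12\bE\Psi(X_V)\leq\varepsilon\|j\|_2^2+C|\bS|$. Now~\eqref{eq:upper} follows from Theorem~\ref{thm:cited}~(A).

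Along an increasing sequence of spaces with dense union, $K_{X_V}$, $Y_V$ and $X_V(j)$ are martingales that converge almost surely to $K_X$, $Y$ and $X(j)$. Hence $\rho_V(j;A)\to\rho(j;A)$ almost surely. The bound~\eqref{eq:upper} gives convergence in $L^1(\bP)$, and it passes to the limit by Fatou's lemma.
\end{proof}

\section{Stability}\label{sec:stability}

Since $\rho(0;1)\geq0$, we can bound the partition function from below by restricting to small fields.

\begin{prop}\label{prop:lower}
For $m\geq1$ there is $C$ such that $\bE\rho(0;1)\geq\re^{-C|\bS|}$ for all $R\geq1$.
\end{prop}
\begin{proof}
Let $X=\sum_{n\geq0}X_n$ be the dyadic decomposition of Definition~\ref{dfn:dyadic}, and let $\cE$ be the event that $\|X_n\|_\infty\leq\eta2^{n/12}$ for all $n$. By Lemma~\ref{lem:K}~(A) we can fix $\eta>0$, independent of $R$, such that on $\cE$
\[
 \|K_{\lambda X}\|\leq\tfrac12,\qquad\|K_{\lambda X}\|^3_{\cI_3}\leq C|\bS| .
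\]
Then $\dett(1+K_{\lambda X})\geq\exp(-C\|K_{\lambda X}\|_{\cI_3}^3)\geq\re^{-C|\bS|}$ on $\cE$.

On a great circle, $X_n$ is a trigonometric polynomial of degree less than $2^nR$. By Bernstein's inequality its Lipschitz constant is at most $2^n\|X_n\|_\infty$. Thus $\|X_n\|_\infty$ is at most twice the maximum of $|X_n|$ over a $2^{-n-1}$-net, which can be chosen with at most $C4^n|\bS|$ points. Since $\Var X_n(x)\leq C$, Theorem~\ref{thm:cited}~(C) gives, with a standard normal variable $\xi$ and some $c>0$,
\[
 \bP(\cE)\geq\prod_{n\geq0}\bP\big(|\xi|\leq c\,2^{n/12}\big)^{C4^n|\bS|}\geq\re^{-C'|\bS|}.
\]
With $t$ from Lemma~\ref{lem:stochastic}, Jensen's inequality yields $t\,\bE[Y|\cE]\leq\log\bE\re^{tY}-\log\bP(\cE)\leq C|\bS|$. A second application gives $\bE[\re^{-Y}|\cE]\geq\re^{-C|\bS|}$. The claim is the product of the three lower bounds.
\end{proof}

\begin{prop}\label{prop:global}
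For all values of the parameters the limit~\eqref{eq:model} exists and is invariant under $SU(2)$. Its restriction to the field $\phi$ is a probability measure $\mu_R$. For every $\varepsilon>0$ there is $C_\varepsilon$ such that for all $R$, $j$ and all monomials~\eqref{eq:monomial}
\begin{equation}\label{eq:global}
 |\lan\re^{\phi(j)}A\ran_R|\leq\re^{C_0k}\,[A]\,\exp\big((\varepsilon\|j\|_\infty^2+C_\varepsilon)|\bS|\big).
\end{equation}
\end{prop}
\begin{proof}
For $m\geq m_{\varepsilon/2}$, Propositions~\ref{prop:upper} and~\ref{prop:lower} show that
\begin{equation}\label{eq:representation}
 \lan\re^{\phi(j)}A\ran_R=\bE\rho(j;A)/\bE\rho(0;1),
\end{equation}
and they give~\eqref{eq:global} with $\varepsilon/2$. For other $m$ we use Remark~\ref{rem:shift}. The shift produces the factor $|\re^{c\int j}|\leq\exp((\varepsilon\|j\|_\infty^2/2+c^2/2\varepsilon)|\bS|)$. The invariance holds for each $N$ in~\eqref{eq:model}.
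\end{proof}

From now on $m$ is taken so large that~\eqref{eq:representation} holds. The assertions that follow are unaffected by the shift.

\section{Reflection positivity}\label{sec:reflection}

The cutoffs in~\eqref{eq:model} do not preserve reflection positivity. For each great circle we replace them by cutoffs that do.

\begin{dfn}\label{dfn:reflection}
For a unit vector $e\in\bR^3$ let $\bS^\pm:=\{x\in\bS:\pm e\cdot x>0\}$, $\theta x:=x-2(e\cdot x)e$ and $Jf:=(\tau\cdot e)f\circ\theta$. Let $\Theta=\Theta_e$ be the antilinear, order-reversing map given by
\[
 \Theta\re^{\phi(j)}=\re^{\phi(\bar j\circ\theta)},\qquad\Theta\psi(f)=-\bar\psi(Jf),\qquad\Theta\bar\psi(f)=-\psi(Jf).
\]
Let $\mathcal A^+$ be the algebra generated by $\re^{\phi(j)}$, $\psi(f)$, $\bar\psi(f)$ with $j\in L^\infty$ and $f\in L^2$ vanishing on $\bS^-$. Let $\mathcal A^+_{\mathrm F}$ be its purely fermionic subalgebra.
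\end{dfn}

The first lemma is known~\cite{OSFermi,JaffeRitter}. We include the proof to fix the signs.

\begin{lem}\label{lem:freeRP}
If $A\in\mathcal A^+_{\mathrm F}$, then $\omega_S(\Theta A\cdot A)\geq0$.
\end{lem}
\begin{proof}
Let $f$ be smooth with compact support in $\bS^+$ and let $u=Sf$. By Lemma~\ref{lem:dirac} we have $Jf=(-D+m)Ju$, and $(D+m)u=0$ on $\bS^-$. Green's formula~\eqref{eq:green} gives
\[
 \lan Jf,Sf\ran=-\int_{\bS^-}\big(\lan DJu,u\ran+\lan Ju,Du\ran\big)=-\int_{\partial\bS^-}|u|^2\leq0 .
\]
Replacing $D$ by $-D$ we get $\lan Jf,S^*f\ran\geq0$. Therefore, for $\ell=\psi(f)+\bar\psi(g)\in\mathcal A^+_{\mathrm F}$,
\[
 \omega_S(\Theta\ell\cdot\ell)=\lan f,SJf\ran-\lan Jg,Sg\ran\geq0 .
\]
Since $JSJ=S^*$, the map $\Theta$ commutes with Wick ordering with respect to $\omega_S$. On Wick monomials the form $\omega_S(\Theta A'\cdot A)$ is the exterior power of the above non-negative form.
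\end{proof}

\begin{lem}\label{lem:kernel}
Consider pairs $(v,A)$, where $A\in\mathcal A^+_{\mathrm F}$ and $v$ is a real Lipschitz function on $\bS^+$ with prescribed boundary values, extended by zero. The kernel
\[
 \big((v',A'),(v,A)\big)\mapsto\re^{Q(v+v'\circ\theta)}\,\Omega(K_{v+v'\circ\theta};\Theta A'\cdot A)
\]
is positive semi-definite.
\end{lem}
\begin{proof}
The function $v+v'\circ\theta$ is Lipschitz on $\bS$. Cutting it off in a strip of width $\eta$ around the equator produces an error of size $O(\eta^{1/2})$ in $L^2$ and $O(\eta^{-1/2})$ in $H^1$. The error tends to zero in $H^{1/4}$ and in $L^3$. By Lemma~\ref{lem:K} we may thus assume that all functions $v$ have compact support in $\bS^+$.

Let $\kappa$ be the smooth cutoff of Lemma~\ref{lem:cutoff} and $W_v:=\kappa v\kappa$. The operator $\kappa$ is an average of the unitaries $\re^{tD}$ with $|t|\leq1/\Lambda$, which propagate supports with unit speed. For large $\Lambda$, $W_v$ is therefore a self-adjoint trace class operator on $L^2(\bS^+)$. Also $W_{v+v'\circ\theta}=W_v+JW_{v'}J$.

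For $W=\sum_i|g_i\ran\lan f_i|$ of finite rank put $\bar\psi W\psi:=\sum_i\bar\psi(g_i)\psi(f_i)$. Then
\[
 \Theta(\bar\psi W\psi)=\bar\psi JW^*J\psi,\qquad
 \omega_S\big(A\,\re^{-\bar\psi W\psi}\big)=\det(1+SW)\,\omega_{(D+m+W)^{-1}}(A).
\]
Apply Lemma~\ref{lem:freeRP} to linear combinations of the elements $A\,\re^{-\bar\psi W\psi}$, with $W$ a spectral truncation of $W_v$, and remove the truncation in trace norm. It follows that $\det(1+SW)\,\omega_{(D+m+W)^{-1}}(\Theta A'\cdot A)$ with $W=W_{v+v'\circ\theta}$ is a positive semi-definite kernel. The exponential factor in Lemma~\ref{lem:cutoff} is local, so it is a product of a positive function of $v$ and the same function of $v'$. Letting $\Lambda\to\infty$ completes the proof.
\end{proof}

\begin{prop}\label{prop:RP}
For every $e$ and all $A,A'\in\mathcal A^+$ we have $\lan\Theta A\cdot A\ran_R\geq0$ and
\begin{equation}\label{eq:CS}
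 |\lan\Theta A'\cdot A\ran_R|^2\leq\lan\Theta A\cdot A\ran_R\,\lan\Theta A'\cdot A'\ran_R .
\end{equation}
\end{prop}
\begin{proof}
The space $H^1$ is the orthogonal sum of $H^1_0(\bS^+)$, $H^1_0(\bS^-)$ and the space of solutions of $(1-\Delta)u=0$ off the equator. Such solutions are even under $\theta$. Let $V=V^+\oplus(V^+\circ\theta)\oplus V^0$. Here $V^+\subset C^\infty_{\mathrm c}(\bS^+)$ is finite-dimensional, and $V^0$ consists of the solutions whose boundary values are trigonometric polynomials of bounded degree. Then $X_V=\xi+\xi'\circ\theta+\zeta$ with independent $\xi,\xi',\zeta$, where $\xi$ and $\xi'$ have the same law on $V^+$ and $\zeta\in V^0$.

Up to a positive constant, $\re^{-Y_V}$ is the product of $\re^{Q(\lambda X_V)}$ and the exponential of a local functional of $X_V$. The latter factorizes over the two hemispheres, and so do the exponentials in $\Theta A\cdot A$. Conditionally on $\zeta$, the regularized expectation of $\Theta A\cdot A$ is thus the integral of the kernel of Lemma~\ref{lem:kernel} against two copies of the same law, with $v=\lambda(\xi+\zeta)1_{\bS^+}$ and $v'=\lambda(\xi'+\zeta)1_{\bS^+}$. So it is non-negative. These spaces $V$ can be chosen increasing with dense union, and Proposition~\ref{prop:upper} gives the first claim. The second is the Cauchy-Schwarz inequality.
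\end{proof}

\section{A priori bound}\label{sec:apriori}

We now replace the area $|\bS|$ in~\eqref{eq:global} by the area of the support of the source. This is the central step of the construction.

\begin{dfn}
The fold $\pi_e:\bS\to\bS$ is the identity on $\{e\cdot x\geq0\}$ and the reflection $\theta$ elsewhere. Let $e_1,e_2,\dots$ be independent and uniform on the unit sphere, and $\Pi_n:=\pi_{e_1}\circ\dots\circ\pi_{e_n}$.
\end{dfn}

\begin{lem}\label{lem:fold}
For every $R$ and every closed set $E\subset\bS$ we have $\limsup_{n}\bP\big(\Pi_n(\bS)\cap E\neq\emptyset\big)\leq|E|/|\bS|$.
\end{lem}
\begin{proof}
For $x,y\in\bS$ we have $|\pi_ex-\pi_ey|^2=|x-y|^2-4\big((e\cdot x)(e\cdot y)\big)_-$. In particular folds are $1$-Lipschitz. The average over $e$ of the subtracted term is a continuous function $c(|x-y|)$, which is positive unless $x=y$. Let $r_n$ be the distance between the images of $x$ and $y$ under $\pi_{e_n}\circ\dots\circ\pi_{e_1}$. Then $\sum_n\bE c(r_n)\leq|x-y|^2$, so $r_n\to0$ in probability. This composition has the same law as $\Pi_n$. Applying this to the pairs of a finite net and using the Lipschitz bound, we get $\operatorname{diam}\Pi_n(\bS)\to0$ in probability.

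Let $y$ be uniform on $\bS$ and independent of the folds. The law of $\Pi_n(y)$ is rotation invariant, hence uniform. If $\Pi_n(\bS)$ meets $E$ and has diameter at most $\eta$, then $\Pi_n(y)$ lies in the $\eta$-neighborhood of $E$. Let $n\to\infty$ and then $\eta\to0$.
\end{proof}

\begin{prop}\label{prop:boson_bound}
For every $\varepsilon>0$, $R\geq1$ and every bounded Borel function $j$
\[
 |\lan\re^{\phi(j)}\ran_R|\leq\exp\big((\varepsilon\|j\|^2_\infty+C_\varepsilon)\,|\supp j|\big).
\]
\end{prop}
\begin{proof}
As $\mu_R$ is a probability measure, we may assume that $j$ is real. Let $p(j):=\log\lan\re^{\phi(j)}\ran_R$. By~\eqref{eq:CS} we have $2p(j)\leq p(j\circ\pi_e)+p(j\circ\pi_{-e})$. Averaging over $e$ and iterating gives
\[
 p(j)\leq\bE\,p(j\circ\Pi_n).
\]
If $\Pi_n(\bS)$ misses $\supp j$, then $p(j\circ\Pi_n)=0$. In any case $p(j\circ\Pi_n)\leq(\varepsilon\|j\|_\infty^2+C_\varepsilon)|\bS|$ by~\eqref{eq:global}. The claim follows from Lemma~\ref{lem:fold}.
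\end{proof}

To include the fermions we divide $\bS$ into $2N$ equal wedges $\bW_1,\dots,\bW_{2N}$ by $N$ planes containing the $x_2$ axis. The maps $\Theta_e$ of these planes transport a monomial supported in one wedge to any other wedge. The result is unique up to a sign, because a product of the operators $J$ that acts trivially on $\bS$ equals $\pm1$. We write $A^\circ$ for the product of the $2N$ copies of $A$. The next lemma is the chessboard estimate of~\cite{FILS}.

\begin{lem}\label{lem:chessboard}
For $l=1,\dots,2N$ let $A_l$ be a product of an exponential $\re^{\phi(j_l)}$ and at most one Fermi field, all supported in $\bW_l$. If $c_l>0$ and $|\lan A_l^\circ\ran_R|\leq c_l^{2N}$, then $|\lan A_1\cdots A_{2N}\ran_R|\leq\prod_lc_l$.
\end{lem}
\begin{proof}
A word places a copy of one of the elements $A_l/c_l$ in each wedge. Its value is the modulus of the expectation of the product. Each of the $N$ planes cuts a word into two halves, and each half can be doubled by reflection. By~\eqref{eq:CS} the value of the word is at most the geometric mean of the values of its two doubles. Hence both doubles of a maximizing word are maximizers. Doubling at the end of a run of $r$ equal letters gives a run of length at least $\min(2r,2N)$. So some constant word is a maximizer, and its value is at most one.
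\end{proof}

\begin{prop}\label{prop:apriori}
For $i=1,\dots,k$ let $\chi_i\in\{\psi,\bar\psi\}$, and let $f_i$ be a bounded spinor supported in a ball of radius $r_i\leq1$ contained in $\{|x_2|\leq R/2\}$. For every $\varepsilon>0$ and every bounded Borel function $j$
\begin{equation}\label{eq:apriori}
 |\lan\re^{\phi(j)}\chi_1(f_1)\cdots\chi_k(f_k)\ran_R|\leq\exp\big((\varepsilon\|j\|^2_\infty+C_\varepsilon)|\supp j|\big)\prod_{i=1}^kC\,r_i^{3/2}\|f_i\|_\infty .
\end{equation}
\end{prop}
\begin{proof}
Fix $R$. Let $N$ be a multiple of $k$, and let $w:=\pi R/N$ be the maximal width of a wedge. Put $f_{i,l}:=k\,f_i1_{\bW_l}$. As $N\to\infty$, the sum of $f_{i,l}$ over $l\equiv i\pmod k$ converges to $f_i$ weakly in $L^2$, hence in the norm $\|\cdot\|_{-1/2}$. By~\eqref{eq:global} it suffices to bound the expectation with each $f_i$ replaced by this sum, and to let $N\to\infty$. Expand the sums and write $j=\sum_lj1_{\bW_l}$. In each term every wedge contains at most one Fermi field, so Lemma~\ref{lem:chessboard} applies.

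If $\bW_l$ contains no Fermi field, Proposition~\ref{prop:boson_bound} allows us to take
\[
 c_l=\exp\big((\varepsilon\|j\|_\infty^2+C_\varepsilon)|\supp j\cap\bW_l|\big).
\]
The product of these constants is at most the exponential in~\eqref{eq:apriori}.

Suppose that $\bW_l$ contains a Fermi field with test function $f\neq0$. Then $A_l^\circ$ contains $N$ fields $\psi$ and $N$ fields $\bar\psi$. Up to signs, the test functions of either kind are $g,\cR g,\dots,\cR^{N-1}g$, where $\|g\|_2=\|f\|_2$ and $\cR$ is the spinor rotation by $2\pi/N$ about the $x_2$ axis. By Lemma~\ref{lem:dirac} the generator of these rotations commutes with $|D_0|$ and its modulus is at most $R|D_0|$. Hence $|\cR-1|^2\leq2|\cR-1|\leq4w|D_0|$ and $\|(\cR-1)g\|^2_{-1/2}\leq4w\|f\|_2^2$. Subtracting from each vector its predecessor, we obtain
\[
 \|g\wedge\cR g\wedge\dots\wedge\cR^{N-1}g\|\leq\|g\|_{-1/2}\,\|(\cR-1)g\|_{-1/2}^{N-1}\leq(4w)^{(N-1)/2}\|f\|_2^N .
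\]
By~\eqref{eq:global} we may therefore take
\[
 c_l=2\re^{C_0/2}\,w^{1/2}\|f\|_2\,\Big(\frac{\exp((\varepsilon\|j\|_\infty^2+C_\varepsilon)|\bS|)}{4w}\Big)^{1/2N}.
\]
The last factor tends to one as $N\to\infty$. For small $w$ at most $Cr_i/(kw)$ indices $l\equiv i$ have $f_{i,l}\neq0$, and $\|f_{i,l}\|_2\leq Ck(r_iw)^{1/2}\|f_i\|_\infty$. Thus $\sum_{l\equiv i}w^{1/2}\|f_{i,l}\|_2\leq Cr_i^{3/2}\|f_i\|_\infty$, which proves~\eqref{eq:apriori}.
\end{proof}

\section{Infinite volume limit}\label{sec:limit}

\begin{prop}\label{prop:limit}
There is $C$ such that for every $L$, all $R\geq R_0(L)$ and all test functions supported in $\{|x|\leq L\}$
\begin{equation}\label{eq:uniform}
 |\cS_R(\chi_1(f_1)\cdots\chi_n(f_n))|\leq C^nn!\prod_i|f_i|_* .
\end{equation}
Every sequence of radii tending to infinity has a subsequence along which $\cS_R$ converges. The limit satisfies Items (A), (C) and (D) of Theorem~\ref{thm:main}.
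\end{prop}
\begin{proof}
Suppose first that each test function is bounded by one and supported in a disc of radius $1/2$. For large $R$ the transported spinors satisfy the assumptions of Proposition~\ref{prop:apriori}. Let $j_1,\dots,j_p$ be the transported scalar test functions. Apply~\eqref{eq:apriori} with $j=\sum_iz_ij_i$ and $|z_i|=1/p$, so that $\|j\|_\infty\leq1$ and $|\supp j|\leq Cp$. Cauchy's formula bounds the coefficient of $z_1\cdots z_p$ by $p^pC^n$. A lattice partition of unity now gives~\eqref{eq:uniform}, since $(1+|x|)^{-3}$ is summable over the lattice.

A diagonal argument over countable dense sets of test functions gives the convergent subsequence and (A). The map $f\mapsto f_R$ intertwines the reflection of the plane with that of Definition~\ref{dfn:reflection} for $e=(1,0,0)$. So (C) holds for $\cS_R$ by Proposition~\ref{prop:RP}, and it passes to the limit.

By Proposition~\ref{prop:boson_bound} the variables $\phi(f_R)$ have exponential moments of all orders, uniformly in $R$. Their joint laws therefore converge together with their moments and exponential moments. The limiting characteristic functional is continuous in $|f|_*$ by (A). Minlos' theorem gives $\mu$, and~\eqref{eq:subgaussian} follows from Proposition~\ref{prop:boson_bound}.
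\end{proof}

\section{Euclidean invariance}\label{sec:Euclidean}

The argument of this section is that of~\cite[Sec.~9]{DDJ}, adapted to spinors. An element $g\in SU(2)$ covering the rotation $O$ acts on scalar functions by $\cR_gf=f\circ O^{-1}$ and on spinors by $\cR_gf=g\,f\circ O^{-1}$.

\begin{prop}\label{prop:invariance}
Every limit $\cS$ satisfies Item (B) of Theorem~\ref{thm:main}.
\end{prop}
\begin{proof}
The element $g=\re^{-\ri\alpha\tau_3/2}$ covers the rotation by $\alpha$ about the $x_3$ axis. The map $f\mapsto f_R$ intertwines its action with the one in Item (B). Hence $\cS_R$ and $\cS$ are rotation invariant.

Fix $t\in\bR$ and let $g_R=1+O(1/R)$ cover the rotation by $t/R$ about the $x_2$ axis. In the coordinates $x=(x_1,x_2)$ of the upper hemisphere this rotation is
\[
 (x_1,x_2)\mapsto\big(x_1\cos(t/R)+(R^2-|x|^2)^{1/2}\sin(t/R),\,x_2\big).
\]
It converges to the translation by $(t,0)$ uniformly on compact sets, and the same holds for the inverse maps. For a test function $f$ and large $R$ we thus have $\cR_{g_R}f_R=(f^R)_R$, where the functions $f^R$ are supported in a fixed disc and converge uniformly to $f^t:=f(\cdot-(t,0))$. By Proposition~\ref{prop:global} and the bound~\eqref{eq:uniform},
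\[
 \cS_R\big(\textstyle\prod_i\chi_i(f_i)\big)=\cS_R\big(\prod_i\chi_i(f_i^R)\big)=\cS_R\big(\prod_i\chi_i(f_i^t)\big)+o(1).
\]
So $\cS$ is invariant under translations along the $x_1$ axis. These and the rotations generate the group.
\end{proof}

\section{Non-triviality}\label{sec:nontrivial}

Throughout this section $R\to\infty$ along the subsequence that defines $\cS$.

\begin{lem}\label{lem:coupling}
There is a coupling of $\phi\sim\mu_R$ and $X$ such that $u:=\phi-X$ satisfies $\bE\int_E(u^2+|\nabla u|^2)\leq C|E|$ for all Borel sets $E\subset\bS$.
\end{lem}
\begin{proof}
The density of $\mu_R$ with respect to the law of $X$ is $\varrho=\rho(0;1)/\bE\rho(0;1)$. By Jensen's inequality and Propositions~\ref{prop:upper} and~\ref{prop:lower}, the relative entropy is at most $\log\bE\varrho^2\leq C|\bS|$. Theorem~\ref{thm:cited}~(B) gives a coupling with $\bE\|u\|_{H^1}^2\leq C|\bS|$. Both marginals are rotation invariant, so we may apply an independent uniform rotation to the pair. The measure $E\mapsto\bE\int_E(u^2+|\nabla u|^2)$ then becomes a multiple of the area.
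\end{proof}

\begin{prop}\label{prop:boson}
The measure $\mu$ is not Gaussian.
\end{prop}
\begin{proof}
Let $f\geq0$ and $\int f=1$. Lemma~\ref{lem:coupling} gives $\bE u(f_R)^2\leq C\|f_R\|_1^2$. Moreover, $\Var X(f_R)\geq\lan f_R,g_R\ran^2/\|g_R\|^2_{H^1}$ for every non-zero real $g\in C^\infty_{\mathrm c}(\bR^2)$. Letting $R\to\infty$ and optimizing over $g$, we get
\[
 (\Var_\mu\phi(f))^{1/2}\geq\lan f,(1-\Delta)^{-1}f\ran_{L^2(\bR^2)}^{1/2}-C .
\]
The right-hand side is positive if $f$ is concentrated enough. On the other hand, \eqref{eq:subgaussian} implies $\log\int\re^{t\phi(f)}\rd\mu=o(t^2)$ as $t\to\infty$. No Gaussian variable has both properties.
\end{proof}

\begin{prop}\label{prop:fermion}
The two-point and four-point functions of the fermions in $\cS$ do not all vanish.
\end{prop}
\begin{proof}
\emph{Step 1: the propagator exists.} Adding a constant $t/\lambda$ to $X$ adds $tS$ to $K:=K_{\lambda X}$. We have $1+K+tS=(1+tS)(1+(1+tS)^{-1}K)$. This is invertible for large $t>0$, because $K$ is compact and $(1+tS)^{-1}\to0$ strongly. So the entire function $t\mapsto\dett(1+K+tS)$ has isolated zeros. The constant mode of $X$ is an independent Gaussian variable. Hence $G:=G(K_{\lambda\phi})$ exists almost surely, and $\lan A\ran_R=\int\omega_G(A)\,\rd\mu_R$.

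\emph{Step 2: a second moment.} Put $\cG:=\ri G\gamma$. For Lipschitz $\phi$ we have $\cG=\ri(H+\ri b)^{-1}$, where $H=\gamma(D_0+m+\lambda\phi)$ is self-adjoint and anticommutes with $\cC$. Therefore $\cG$ commutes with $\cC$ and $\cG+\cG^*=2b\,\cG^*\cG$. By continuity in $K$ both identities hold almost surely. Let $\cC f=f$ and $\cC g=g$, so that $\lan f,\cG g\ran$ is real. If $b\neq0$, then
\[
 \lan f,\cG g\ran^2\leq\|f\|_2^2\,\|\cG g\|_2^2=\|f\|_2^2\,\lan g,\cG g\ran/b .
\]
If $b=0$, then $\cG$ is antisymmetric and $\lan f,\cG g\ran^2=\lan f,\cG f\ran\lan g,\cG g\ran-\lan f,\cG g\ran\lan g,\cG f\ran$. In both cases the expectation of $\lan f,\cG g\ran^2$ is bounded by a two-point or a four-point function.

Every spinor is $f+\ri f'$ with $f,f'$ fixed by $\cC$. In the coordinates $(x_1,x_2)$ the matrices defining $\cC$ and $\gamma$ converge to constant ones. Let $\bB_s\subset\bR^2$ be the disc of radius $s$. By~\eqref{eq:uniform}, for all $f,g$ supported in $\bB_3$ and large $R$,
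\[
 \int|\lan f_R,Gg_R\ran|^2\,\rd\mu_R\leq C\|f\|^2_\infty\|g\|^2_\infty .
\]
Assume now that the proposition is false. Then the left-hand side tends to zero. Fix $0\neq g\in C^\infty_{\mathrm c}(\bB_1;\bC^2)$, and let $y$ be the spinor $Gg_R$ written in coordinates. Write $\|\cdot\|_{\alpha,s}$ for the norm of $H^\alpha(\bB_s)$. Expanding a cutoff of $y$ in a Fourier series and using dominated convergence, we get
\begin{equation}\label{eq:vanishing}
 \int\|y\|^2_{-2,2}\,\rd\mu_R\to0 .
\end{equation}

\emph{Step 3: the Dirac equation.} The spinor $y$ belongs to $H^{1/2}$ and solves $(D+m+\lambda\phi)y=g$. In coordinates, the coefficients of $D$ converge with all derivatives to those of $\tau_1\partial_1+\tau_2\partial_2+\ri b\tau_3$. The free field is bounded in probability in the H\"older-Besov space $C^{-1/8}(\bB_3)$, uniformly in $R$, and $H^1(\bB_3)\subset C^{-1/8}(\bB_3)$. By Lemma~\ref{lem:coupling} there is $M$ such that $\|\phi\|_{C^{-1/8}(\bB_3)}\leq M$ with probability at least $1/2$ for all large $R$. We work on this event, where multiplication by $\phi$ is locally bounded from $H^{1/4}$ to $H^{-1/2}$. Constants may depend on $M$ and $g$.

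Let $1\leq s<t\leq2$. Apply the elliptic estimate $\|v\|_{H^{1/2}}\leq C(\|Dv\|_{H^{-1/2}}+\|v\|_{H^{-1/2}})$ to the product of $y$ and a cutoff which equals one on $\bB_s$ and is supported in $\bB_t$. Then use $\|y\|_{1/4,t}\leq C\|y\|_{1/2,t}^{9/10}\|y\|_{-2,t}^{1/10}$. For some $p>0$ this gives
\[
 \|y\|_{1/2,s}\leq C(t-s)^{-p}\big(1+\|y\|_{1/4,t}\big)\leq\tfrac12\|y\|_{1/2,t}+C(t-s)^{-10p}\big(1+\|y\|_{-2,2}\big).
\]
Iterate along the radii $2-\vartheta^n$, with $\vartheta<1$ and $\vartheta^{10p}>1/2$. As $\|y\|_{1/2,2}<\infty$, we obtain $\|y\|_{1/2,1}\leq C(1+\|y\|_{-2,2})$. Testing the equation with $g$ yields
\[
 \|g\|_2^2\leq C\|y\|_{1/4,1}\leq C\big(1+\|y\|_{-2,2}\big)^{9/10}\|y\|_{-2,2}^{1/10}.
\]
So $\|y\|_{-2,2}$ exceeds a positive constant with probability at least $1/2$. This contradicts~\eqref{eq:vanishing}.
\end{proof}

It remains to exclude that the last two propositions are due to coinciding points.

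\begin{lem}\label{lem:contact}
If a truncated Schwinger function of $\phi$, or a purely fermionic Schwinger function, vanishes at non-coinciding points, then it vanishes identically.
\end{lem}
\begin{proof}
Such a function is multilinear and bounded by a constant times a product with one factor for each test function. A test function that is bounded by one and supported in a disc of radius $r$ contributes a factor $o(r)$. For fermions this follows from~\eqref{eq:apriori}. For bosons the factor is $\|\phi(f)\|_{L^n(\mu)}$, where $n$ is the order. By~\eqref{eq:subgaussian} applied to $\pm f/(\varepsilon^{1/2}r)$, it is at most $C_n\varepsilon^{1/2}r$ for small $r$.

Decompose $n$ compactly supported test functions with a partition of unity at scale $r$. The terms in which no two cells are adjacent vanish by assumption. By inclusion and exclusion, the rest is a signed sum over graphs on $\{1,\dots,n\}$ with at least one edge, where each edge forces two cells to be adjacent. Isolated vertices sum back to the original test functions. Every other connected component gives $O(r^{-2})$ terms of size $o(r^2)$. Let $r\to0$.
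\end{proof}

\appendix

\section{Dirac operator}\label{sec:dirac}

In Appendices~\ref{sec:dirac} and~\ref{sec:det} the constants $C$ do not depend on $R\geq1$, $m\geq1$ and $b$.

\begin{lem}\label{lem:dirac}
The operators $D_0$ and $D$ are skew-adjoint and commute with $SU(2)$. We have $\gamma D_0=-D_0\gamma$, $D^2=D_0^2-b^2$, $JDJ=-D$, and $[D,v]=\tau\cdot\nabla v$ for scalar $v$. The eigenvalues of $|D_0|$ are $n/R$ with $n\geq1$, and each eigenspace consists of two representations of spin $n-\frac12$. The antiunitary map $\cC f:=\gamma\tau_2\bar f$ satisfies $\cC^2=1$, commutes with $D_0$ and $D$, and anticommutes with $\gamma$. For smooth spinors
\begin{equation}\label{eq:green}
 \int_{\bS^-}\big(\lan Df,g\ran+\lan f,Dg\ran\big)=\int_{\partial\bS^-}\lan f,(\tau\cdot e)g\ran .
\end{equation}
\end{lem}
\begin{proof}
The relations $\tau_i\tau_l+\tau_l\tau_i=2\delta_{il}$ give $(\tau\cdot\nabla)\gamma+\gamma(\tau\cdot\nabla)=2/R$. The divergence theorem on $\bS$ gives $\nabla^*=-\nabla+2x/R^2$ and~\eqref{eq:green}. Conjugation by $J$, and likewise conjugation by $f\mapsto\tau_2\bar f$, changes the signs of $\tau\cdot\nabla$ and $\gamma$. The algebraic claims follow. With the angular momentum $L=-\ri x\times\nabla$ we have $D_0=-\gamma(\tau\cdot L+1)/R$. On the two representations of total spin $n-\frac12$ the operator $\tau\cdot L+1$ equals $\pm n$.
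\end{proof}

If a trace class operator $A$ commutes with $SU(2)$, then by homogeneity
\begin{equation}\label{eq:homogeneity}
 \Tr(Av)=\tr A\,\textstyle\int v\qquad\text{for bounded scalar }v .
\end{equation}
By Lemma~\ref{lem:dirac} we have $\tr1(T^{-1}\leq E)\leq E^2/\pi$, and this trace vanishes for $E<m$. Consequently, for $p>2$,
\begin{equation}\label{eq:counting}
 \tr\big(T\,1(T^{-1}\leq E)\big)\leq CE,\qquad\tr\big(T^p\,1(T^{-1}>E)\big)\leq C_p\max(E,m)^{2-p}.
\end{equation}
Let $P_p$ be the eigenprojections of $-\ri D$. Put $\lan p\ran:=(m^2+p^2)^{1/2}$ and $r(p):=(m+\ri p)^{-1}$. For real Lipschitz $v$ the weights $w(p,p'):=\|P_pvP_{p'}\|^2_{\cI_2}$ are symmetric. By~\eqref{eq:homogeneity} and $(\tau\cdot\nabla v)^2=|\nabla v|^2$,
\begin{equation}\label{eq:weights}
 \sum_{p'}w(p,p')=\tr P_p\,\|v\|_2^2,\qquad\sum_{p'}(p-p')^2w(p,p')=\tr P_p\,\|\nabla v\|_2^2 .
\end{equation}

\begin{dfn}\label{dfn:dyadic}
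The $0$-th dyadic block is spanned by the spherical harmonics of degree $\ell<R$. For $n\geq1$ the $n$-th block is spanned by those with $2^{n-1}R\leq\ell<2^nR$.
\end{dfn}

\begin{lem}\label{lem:K}
Let $v$ be real and Lipschitz.
\begin{enumerate}
\item[(A)] $\|K_v\|_{\cI_3}\leq C\|v\|_3$. If $v$ is in the $n$-th block, then $\|K_v\|_{\cI_3}\leq C2^{-n/6}\|v\|_3$ and $\|K_v\|\leq C2^{-n/2}\|v\|_\infty$.
\item[(B)] $s_n(K_v)\leq Cn^{-1/2}\|v\|_2$.
\item[(C)] $\|K_v+K_v^*\|^2_{\cI_2}\leq C(\|v\|_2^2+m^{-2}\|\nabla v\|_2^2)$.
\item[(D)] $Q(v)=-\lan v,qv\ran$, where $q$ is a function of $\Delta$ and $0\leq q\leq C(1-\Delta)^{1/4}$.
\end{enumerate}
\end{lem}
\begin{proof}
(A) Let $A\geq0$ be a function of $T$. The Lieb-Thirring trace inequality and~\eqref{eq:homogeneity} give
\[
 \|A|v|^{1/2}\|^6_{\cI_6}=\Tr(A|v|A)^3\leq\Tr(A^6|v|^3)=\tr A^6\,\|v\|_3^3 .
\]
The first bound follows by H\"older's inequality and~\eqref{eq:counting}. Now let $n\geq1$ and $P:=1(|D_0|\leq2^{n-2})$. The range of $P$ contains only spins less than $2^{n-2}R$, so $PvP=0$ by the triangle rule for spins. Hence $K_v=(1-P)K_v+PK_v(1-P)$. It remains to use $\tr(T^3(1-P))\leq C2^{-n}$ and $\|T(1-P)\|\leq2^{2-n}$.

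(B) We follow Rumin's method~\cite{Rumin,Frank}. For orthonormal $e_1,\dots,e_n$ let $\varrho:=\sum_i|T^{1/2}e_i|^2$ and $\varrho_E:=\sum_i|T^{1/2}1(T^{-1}>E)e_i|^2$. Bessel's inequality and~\eqref{eq:counting} give $\varrho^{1/2}\leq\varrho_E^{1/2}+(CE)^{1/2}$ pointwise. Therefore
\[
 n=\int_0^\infty\!\!\int_\bS\varrho_E\,\rd E\geq\int_\bS\int_0^\infty\big(\varrho^{1/2}-(CE)^{1/2}\big)_+^2\,\rd E=\frac{\|\varrho\|_2^2}{6C}.
\]
Take for $e_i$ the eigenvectors of $T^{1/2}vT^{1/2}$ with the $n$ eigenvalues of largest modulus. Then $n\,s_n(K_v)\leq\int|v|\varrho\leq Cn^{1/2}\|v\|_2$.

(C) Let $u(p):=\lan p\ran r(p)$. The squared norm equals $\sum|u(p)+\overline{u(p')}|^2\lan p\ran^{-1}\lan p'\ran^{-1}w(p,p')$. The inequality $\big|z/|z|+z'/|z'|\big|\leq2|z+z'|/\max(|z|,|z'|)$ bounds the coefficient of $w$ by $4(4m^2+(p-p')^2)(\lan p\ran^{-4}+\lan p'\ran^{-4})$. Now use~\eqref{eq:weights} and $\tr T^4\leq Cm^{-2}$.

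(D) We have $Q(v)=-\frac14\sum|r(p)+\overline{r(p')}|^2w(p,p')$. If $\lan p\ran\leq\lan p'\ran$, then
\begin{equation}\label{eq:r}
 |r(p)+\overline{r(p')}|^2=\frac{4m^2+(p-p')^2}{\lan p\ran^2\lan p'\ran^2}\leq\frac{4m^2}{\lan p\ran^4}+\frac{C|p-p'|^{1/2}}{\lan p\ran^{5/2}} .
\end{equation}
H\"older's inequality in $p'$, together with~\eqref{eq:weights} and~\eqref{eq:counting}, gives $|Q(v)|\leq C\|v\|_2^2+C\|v\|_2^{3/2}\|\nabla v\|_2^{1/2}$. The form $Q$ is rotation invariant. By Schur's lemma it is diagonal in spherical harmonics, and the claim follows.
\end{proof}

\begin{lem}\label{lem:cutoff}
Let $\kappa(p)$ be either $1(|p|\leq\Lambda)$ or $\kappa_0(p/\Lambda)$. Here $\kappa_0$ is an even real Schwartz function with $\kappa_0(0)=1$ whose Fourier transform is supported in $[-1,1]$. Write $\kappa$ also for $\kappa(-\ri D)$, and let $W:=\kappa v\kappa$ with $v$ real and Lipschitz. Then
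\[
 \lim_{\Lambda\to\infty}\det(1+SW)\,\omega_{(D+m+W)^{-1}}(A)\,\exp\Big(-m\tr(\kappa^2T^2)\textstyle\int v-\frac12\tr(\kappa^4T^2)\int v^2\Big)=\re^{Q(v)}\,\Omega(K_v;A).
\]
\end{lem}
\begin{proof}
The first two factors equal $\Omega(\kappa K_v\kappa;A)\exp\big(\Tr(\kappa^2Sv)-\frac12\Tr(\kappa^2Sv)^2\big)$, and $\kappa K_v\kappa\to K_v$ in $\cI_3$. Both traces are real, because the operators commute with $\cC$. By~\eqref{eq:homogeneity} the first trace is $m\tr(\kappa^2T^2)\int v$. Put $r_\Lambda:=\kappa^2r$. The identity $-2\Rea(zz')=|z|^2+|z'|^2-|z+\bar z'|^2$ and~\eqref{eq:weights} give
\[
 -\tfrac12\Tr(\kappa^2Sv)^2=\tfrac12\tr(\kappa^4T^2)\textstyle\int v^2-\tfrac14\sum|r_\Lambda(p)+\overline{r_\Lambda(p')}|^2w(p,p').
\]
We have to show that the last term tends to $Q(v)$.

For the smooth cutoff and $\Lambda\geq m$ we have $|\kappa(p)^2-\kappa(p')^2|\leq C|p-p'|/\lan p\ran$. By the equality in~\eqref{eq:r} this implies $|r_\Lambda(p)+\overline{r_\Lambda(p')}|\leq C|r(p)+\overline{r(p')}|$, and dominated convergence applies.

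For the sharp cutoff the terms with $|p|,|p'|\leq\Lambda$ converge monotonically. By~\eqref{eq:weights} the terms with $|p|\leq\Lambda<|p'|$ sum to at most a constant, depending on $v$, times
\[
 \sum_{|p|\leq\Lambda}\tr P_p\,\lan p\ran^{-2}\big(1+(\Lambda-|p|)^2\big)^{-1}.
\]
This tends to zero at fixed $R$ by Lemma~\ref{lem:dirac}.
\end{proof}

\section{Determinant estimates}\label{sec:det}

We use the continuity and analyticity of $\dett$ on $\cI_3$ and the inequalities of Schur, Weyl and Ky Fan; see~\cite[Ch.~1 and~9]{Simon}.

\begin{lem}\label{lem:det}
For any vectors $e_1,\dots,e_k,e'_1,\dots,e'_k$ the function
\[
 I(K):=\dett(1+K)\det[\lan e_i,(1+K)^{-1}e'_l\ran]
\]
extends continuously to $\cI_3$. There is an absolute constant $C_0$ with the following property. If $K=K'+K''$, $\|\Rea K'\|_{\cI_2}\leq\alpha$ and $s_n(K')\leq\alpha n^{-1/2}$ for all $n$, then
\[
 |I(K)|\leq\exp\big(C_0(k+\alpha^2+\|K''\|^3_{\cI_3})\big)\,\|e_1\wedge\dots\wedge e_k\|\,\|e'_1\wedge\dots\wedge e'_k\| .
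\]
\end{lem}
\begin{proof}
Let first $k=0$. Then $\log|I(K)|=\sum_ng(z_n)$, where $z_n$ are the eigenvalues of $K$ and $g(z):=\log|1+z|-\Rea z+\frac12\Rea z^2$. From $\log|1+z|\leq\Rea z+\frac12|z|^2$ we get $g(z)\leq(\Rea z)^2$. Also $g(z)\leq C|z|^3$ for $|z|\leq1$. With the convex function $\Gamma(t):=|t|^3/(1+|t|)$ it follows that
\[
 g(z)\leq C\,\Gamma(\Rea z)+C\log(1+|z|^3),\qquad z\in\bC .
\]
The numbers $\Rea z_n$ are diagonal elements of $\Rea K$ in a Schur system, so $\sum\Gamma(\Rea z_n)\leq\sum\Gamma(s_n(\Rea K))$ by Jensen's inequality. The function $t\mapsto\log(1+\re^{3t})$ is convex and increasing, so $\sum\log(1+|z_n|^3)\leq\sum\log(1+s_n(K)^3)$ by Weyl's inequality. Next, $s_{2n-1}(K)\leq s_n(K')+s_n(K'')$, and likewise for the real parts. For $s,t\geq0$ we have
\[
 \Gamma(s+t)\leq4s^2+8t^3,\qquad\log(1+(s+t)^3)\leq\log(1+8s^3)+8t^3 .
\]
Finally, $\sum_n\log(1+8\alpha^3n^{-3/2})\leq\int_0^\infty\log(1+8\alpha^3t^{-3/2})\,\rd t=C\alpha^2$. This proves the case $k=0$.

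For $k\geq1$ we may assume by multilinearity and antisymmetry that both families are orthonormal. Let $E:=\sum_i|e'_i\ran\lan e_i|$. If $1+K$ is invertible, then
\[
 \dett(1+K)\det[\delta_{il}+z\lan e_i,(1+K)^{-1}e'_l\ran]=\dett(1+K+zE)\,\re^{z\Tr E-z\Tr KE-\frac12z^2\Tr E^2},
\]
and $I(K)$ is the coefficient of $z^k$. Cauchy's formula on $|z|=1$, applied to the right-hand side, defines the continuous extension. We have $\|K''+zE\|^3_{\cI_3}\leq4\|K''\|^3_{\cI_3}+4k$ and $|\Tr E|,|\Tr E^2|\leq k$. Moreover,
\[
 |\Tr KE|\leq2\alpha k^{1/2}+\|K''\|_{\cI_3}k^{2/3}\leq C(k+\alpha^2+\|K''\|^3_{\cI_3}).
\]
The bound now follows from the case $k=0$.
\end{proof}

\section{Stochastic estimates}\label{sec:stochastic}

\begin{thm}\label{thm:cited}
\leavevmode
\begin{enumerate}
\item[(A)] \cite{Talagrand,BobkovGotze} Let $\xi$ be a standard Gaussian vector in a Euclidean space. If $\Phi,\Psi$ are measurable, $\Psi(\xi)$ is integrable and $\Phi(x+u)\leq\Psi(x)+\frac12|u|^2$ for all $x,u$, then $\bE\re^{\Phi(\xi)}\leq\re^{\bE\Psi(\xi)}$.
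\item[(B)] \cite{Talagrand,FeyelUstunel} Let a probability measure have relative entropy $\mathcal H$ with respect to a centered Gaussian measure. Then the two can be coupled so that the squared Cameron-Martin norm of the difference has expectation at most $2\mathcal H$.
\item[(C)] \cite{Sidak} For countably many centered jointly Gaussian variables, $\bP(|\xi_i|\leq t_i\ \forall i)\geq\prod_i\bP(|\xi_i|\leq t_i)$.
\end{enumerate}
\end{thm}

\begin{lem}\label{lem:stochastic}
Let $X_n$ be the component of $X$ in the $n$-th dyadic block. Then $\Var X_n(x)\leq C$, and the series $K_X:=\sum_nK_{X_n}$ converges in $\cI_3$ almost surely. There are a random variable $Y$ and a number $t>0$, independent of $R$, such that
\[
 \bE\|K_X\|^3_{\cI_3}\leq C|\bS|,\qquad\bE\|BX\|^2_{H^{-1}}\leq C|\bS|,\qquad\bE\re^{tY}\leq\re^{C|\bS|}.
\]
For every $V$, the variables $K_{X_V}$, $BX_V$ and $Y_V$ are the conditional expectations of $K_X$, $BX$ and $Y$ given $X_V$.
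\end{lem}
\begin{proof}
Put $\nu_\ell:=1+\ell(\ell+1)/R^2$. The variance of $X_n(x)$ is the sum of $(2\ell+1)/(|\bS|\nu_\ell)$ over the block, which is bounded. Hence $\bE\|X_n\|_3^3\leq C|\bS|$, and the claims about $K_X$ follow from Lemma~\ref{lem:K}~(A).

Write $X=\sum_i\xi_ie_i$, with an orthonormal basis $(e_i)$ of $H^1$ and independent standard normal $\xi_i$. By Lemmas~\ref{lem:F} and~\ref{lem:K}~(D), the eigenvalues of the matrix $\lan e_i,Be_l\ran$ are bounded in modulus by $C\nu_\ell^{-3/4}$, with multiplicity $2\ell+1$. Its squared Hilbert-Schmidt norm equals $\bE\|BX\|^2_{H^{-1}}$ and is at most $C\sum_\ell(2\ell+1)\nu_\ell^{-3/2}\leq C|\bS|$. So
\[
 Y:=\sum_{i,l}\lan e_i,Be_l\ran(\xi_i\xi_l-\delta_{il})-\beta\textstyle\int X
\]
converges in $L^2(\bP)$ and does not depend on the basis. The exponential bound follows by diagonalization from $\bE\re^{s(\xi^2-1)}\leq\re^{2s^2}$ for $|s|\leq1/4$, from $\Var\int X=|\bS|$ and $|\beta|\leq C$, and from the Cauchy-Schwarz inequality. For the last claim choose a basis whose first elements span $V$, and note that the matrix elements of $K_X$ between eigenspinors of $D$ are linear in $X$.
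\end{proof}

\end{document}
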